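\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\St}{\operatorname{St}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{defn}{Definition}

\begin{document}

\title{\textbf{On embedding all $n$-manifolds \\ into a single $(n+k)$-manifold}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If $n$ is large and $k\le n\exp(-3\sqrt{\log n})$, then no closed topological $(n+k)$-manifold contains a locally flat copy of every simply-connected, closed PL $n$-manifold. The least codimension of such a universal target is therefore $n^{1-o(1)}$. For the simply-connected, closed smooth $n$-manifolds, a universal closed target of dimension $n+1$ exists if and only if $n\le 5$.
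\end{abstract}

\section{Introduction and some prerequisites}
\label{section:intro}

By Whitney's theorem, the sphere $S^{2n}$ contains all closed smooth $n$-manifolds. One may hope to save many dimensions by using a more complicated target, which can absorb the characteristic classes that obstruct embeddings into spheres. Ding, Wang and Yao \cite{DWY} posed the following problem, for topologically flat as well as for smooth embeddings:

\textit{Determine the least $e_n$ for which one closed manifold of dimension $n+e_n$ contains every connected, closed $n$-manifold.}

In this paper $e_n$ refers to the topological version: the manifolds need not be smooth, and the embeddings are locally flat.

\medskip
{\bf Known results.} (i) As recorded in \cite{DWY}, $e_n\le n$, $e_0=e_1=0$, $e_2=1$ and $e_3=2$. The lower bound for $e_3$ is due to Kawauchi \cite{Ka} and Shiomi \cite{Shi}.

(ii) The main theorem of \cite{DWY} gives $e_n\ge2$ when $n$ is composite and not a power of $2$. For these $n$, no closed $(n+1)$-manifold contains all simply-connected, closed smooth $n$-manifolds.

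(iii) In the positive direction, Ghanwat and Pancholi \cite{GP} embed all orientable, closed smooth $4$-manifolds into $\CP^3$.

\medskip
Our main result replaces the codimension $1$ in (ii) by a codimension which is almost linear in $n$.

\medskip
\textbf{Theorem~\ref{thm:main}.} \textit{Let $n$ be sufficiently large and let $k\le n\exp(-3\sqrt{\log n})$. For every closed topological $(n+k)$-manifold $W$, there is a simply-connected, closed PL $n$-manifold which has no locally flat embedding into $W$.}

\medskip
Hence $e_n=n^{1-o(1)}$, and the exponent $1$ cannot be improved.

The authors of \cite{DWY} expected their theorem on smooth manifolds to hold for every $n\ge5$. Our second result gives its exact range. The expectation is correct for $n\ge 6$ and fails for $n=5$.

\medskip
\textbf{Theorem~\ref{thm:codimone}.} \textit{Let $n\ge2$. A closed $(n+1)$-manifold containing a locally flat copy of every simply-connected, closed smooth $n$-manifold exists if and only if $n\le5$.}

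\begin{rem}
The manifolds constructed for Theorem~\ref{thm:main} are not smoothable, and for smooth manifolds we prove only Theorem~\ref{thm:codimone}. We do not decide whether $e_n/n$ tends to zero. No hypothesis is made on the normal bundle of the embedding, not even that one exists.
\end{rem}

\textbf{The organization of the paper and an outline of the proofs.}

In Section~\ref{section:obstr} we attach to $m$ pairs of cohomology classes of $W$ an obstruction to embeddings into $W$, which is effective in codimensions up to a constant times $m$. Cyclic power operations are a classical tool in embedding problems (cf.\ \cite{Wu}). Here they are combined with the fact that, over a compact $W$, certain modules have torsion of bounded exponent.

Since $W$ is arbitrary, the classes must be characteristic classes. Section~\ref{section:exotic} provides $m$ pairs of characteristic classes of spherical fibrations, of degree only $\exp(O(\sqrt{\log m}))$, which are independent on PL manifolds. It also shows that they cannot be cancelled by the normal fibration of an embedding of small codimension.

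In Section~\ref{section:main} we construct, by products and surgery, a manifold on which the obstruction is non-zero. Section~\ref{section:codimone}, which is independent of Sections~\ref{section:obstr}--\ref{section:main}, proves Theorem~\ref{thm:codimone}. Its negative half is a mod $2$ variant of the argument of \cite{DWY}, and its positive half rests on classification theorems.

\medskip
{\bf Prerequisites on power operations.} In Sections~\ref{section:intro}--\ref{section:main}, (co)homology has coefficients in $\FF=\FF_3$ unless others are shown. Let $C$ be the cyclic group of order $3$, and let $t$ generate $H^2(BC)$. For a compact ANR $X$, let $D(X)$ and $D_C(X)$ be the derived categories of sheaves of $\FF$-modules and of $\FF[C]$-modules on $X$. We write a constant sheaf as its stalk. Thus $H^j(X;E)={\rm Hom}_{D(X)}(\FF,E[j])$, and ${\rm Hom}_{D_C(X)}(\FF,\FF[j])=H^j(X\times BC)$.

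The functor $E\mapsto E^{\otimes3}$, with $C$ permuting the factors, preserves quasi-isomorphisms. So it defines a non-additive functor $D(X)\to D_C(X)$ compatible with tensor products. It takes $u\in H^c(X)$ to Steenrod's power $\St(u)\in H^{3c}(X\times BC)$, which is natural, and multiplicative up to sign (cf.\ \cite[Chapter~VII]{SE}, \cite{Ep}). We have
\begin{equation}
\St(y)=y^3-t^2y,\qquad \St(\iota)=\pm t^q\iota, \label{eq:St}
\end{equation}
when $y$ is the reduction of an integral class of degree $2$, and $\iota$ generates $H^q(S^q)$ or $H^q(\RR^q,\RR^q\setminus0)$. For a closed oriented manifold $M$, evaluation on $[M]$ gives a map $\int_M:H^*(M\times BC)\to H^*(BC)$.

\medskip
{\bf Prerequisites on normal data.} The space $BSG$ classifies stable oriented spherical fibrations. For $x\in H^*(BSG)$ and a closed oriented topological manifold $M$, we write $x(M)$ for the class $x$ of the stable normal fibration of $M$. A primitive $x$ is additive under Whitney sum. A class of odd degree vanishes on oriented vector bundles, as $H^{\rm odd}(BSO)=0$.

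Let $B$ be a connected complex with finite skeleta, carrying a stable oriented PL bundle. A \textit{$B$-manifold} is a closed oriented PL manifold with a map to $B$ and an identification of its stable normal bundle with the induced bundle. We use surgery below the middle dimension in the following form \cite[Theorem~1.2]{Wa2}, which also holds in the smooth category.

\medskip
(S) \textit{If $n\ge2s$, every $n$-dimensional $B$-manifold $M_0$ is $B$-bordant to one whose map to $B$ is $s$-connected, by a bordism obtained from $M_0\times[0,1]$ by attaching handles of index at most $s$.}

\section{Special classes and a cohomological obstruction for the embedding}
\label{section:obstr}

Let $X$ be a compact ANR with classes $x_i,x_i'\in H^d(X)$, $1\le i\le m$, where $d\ge2$. For a module $\Lambda$ over the polynomial ring $\FF[z]$, define $E_i(\Lambda)\in D(X)$ by the triangle
\begin{equation}
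E_i(\Lambda)\longrightarrow\Lambda\xrightarrow{\ x_i'-zx_i\ }\Lambda[d]. \label{eq:triangle}
\end{equation}
To be specific, take an injective resolution $\FF\to\mathcal I$, represent $x_i,x_i'$ by chain maps $\FF\to\mathcal I[d]$, and let $E_i(\Lambda)$ be the shifted mapping cone of $x_i'-zx_i:\Lambda\to\Lambda\otimes\mathcal I[d]$. Then $E_i$ is an exact functor with values in complexes of sheaves of $\FF[z]$-modules. All tensor products are over $\FF$.

If $\Lambda$ is $\FF[z]$, or $\FF[z]/(z^N)$ with $N>l$, let $\rho_l:E_i(\Lambda)\to\Lambda\to\FF$ take the coefficient of $z^l$. Put $\rho_{-1}=0$. The composite in (\ref{eq:triangle}) is zero, so in $D(X)$
\begin{equation}
x_i'\,\rho_l=x_i\,\rho_{l-1}. \label{eq:rho}
\end{equation}
For a positive integer $a$, put $\Lambda_a=\FF[z]/(z^{3a+1})$.

\begin{defn}
A class in $H^*(X)$ is \textit{special of type} $(a_1,\ldots,a_m)$ if it lies in the image of
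$$\rho=\rho_{2a_1}\otimes\cdots\otimes\rho_{2a_m}:\ H^*\bigl(X;E_1(\Lambda_{a_1})\otimes\cdots\otimes E_m(\Lambda_{a_m})\bigr)\longrightarrow H^*(X).$$
\end{defn}

The triangle (\ref{eq:triangle}) is unique up to isomorphism, so this notion depends only on the cohomology classes $x_i,x_i'$. It is preserved by pull-back.

\begin{prop}
\label{prop:obstr}
Let $W$ be a closed oriented topological $(n+k)$-manifold with classes $x_i,x_i'\in H^d(W)$, $1\le i\le m$. There is a type $(a_1,\ldots,a_m)$ with the following property. For every locally flat embedding $f:M\to W$ of a connected, closed, oriented $n$-manifold, there is a class $\varepsilon\in H^{2k}(M\times BC)$ such that

(i) $\varepsilon$ restricts to $\pm t^k$ on ${\rm pt}\times BC$,

(ii) if $y\in H^*(M)$ is special of this type with respect to $f^*x_i,f^*x_i'$, then
$$\int_M f^*(x_1\cdots x_m)\,\St(y)\,\varepsilon\ \in\ H^{\ge m}(BC).$$
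\end{prop}

We need two lemmas. The first is where the compactness of $W$ is used.

\begin{lem}
\label{lem:lift}
There is a type $(a_1,\ldots,a_m)$ such that every special class of this type in $H^*(W)$ is the image under $\rho_{2a_1}\otimes\cdots\otimes\rho_{2a_m}$ of a class in $H^*\bigl(W;\bigotimes_iE_i(\FF[z])\bigr)$.
\end{lem}

\begin{proof}
Suppose that $a_1,\ldots,a_{i-1}$ have been chosen, and put
$$H_i=H^*\Bigl(W;\ \bigotimes_{j<i}E_j(\Lambda_{a_j})\otimes\bigotimes_{j\ge i}E_j(\FF[z])\Bigr).$$
This is a module over $\FF[z_i,\ldots,z_m]$, where $z_j$ acts on the $j$-th factor. It is finitely generated. Indeed $H^*(W)$ is finite dimensional, and the coefficient complex has a finite filtration whose quotients are quasi-isomorphic to shifts of constant sheaves with finitely generated stalks. So we can choose $a_i\ge1$ such that $z_i^{a_i}$ kills all the $z_i$-power torsion of $H_i$. This defines the type, and $H_{m+1}$ is the group in the definition of special classes.

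It suffices to show that for each $w\in H_{i+1}$, some class in $H_i$ has the same image in $H^*(W)$. Write $a=a_i$, and apply the diagram
$$\begin{array}{ccccccccc}
0&\to&\FF[z]&\xrightarrow{z^{3a+1}}&\FF[z]&\to&\FF[z]/(z^{3a+1})&\to&0\\
&&\ \ \downarrow{\scriptstyle z^a}&&\|&&\downarrow\\
0&\to&\FF[z]&\xrightarrow{z^{2a+1}}&\FF[z]&\to&\FF[z]/(z^{2a+1})&\to&0
\end{array}$$
in the $i$-th factor. The coboundary $\delta w\in H_i$ is killed by $z_i^{3a+1}$, hence by $z_i^a$. The reduction of $w$ modulo $z^{2a+1}$ has coboundary $z_i^a\delta w=0$, so it lifts to $H_i$. Since $\rho_{2a}$ factors through this reduction, the lift is as required.
\end{proof}

The second lemma is a standard nilpotence argument.

\begin{lem}
\label{lem:nil}
Let $\varphi_i:G_i\to\FF[d]$, $1\le i\le m$, be morphisms in $D_C(X)$ which become zero in $D(X)$. For every morphism $w:\FF\to(G_1\otimes\cdots\otimes G_m)[c]$ in $D_C(X)$, the class $(\varphi_1\otimes\cdots\otimes\varphi_m)\circ w$ lies in $H^*(X)\otimes H^{\ge m}(BC)$.
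\end{lem}

\begin{proof}
Let $P_j$ be the part in homological degrees $<j$ of the standard periodic free resolution of $\FF$ over $\FF[C]$, and let $\eta_j:P_j\to\FF$ be the augmentation. Composition with $\eta_m$ is the projection of $H^*(X\times BC)$ onto $H^*(X)\otimes H^{<m}(BC)$. So it is enough to prove that $\varphi_1\otimes\cdots\otimes\varphi_j\otimes\eta_j=0$ for all $j\le m$.

This is clear for $j=0$. If it holds for $j-1$, then $\varphi_1\otimes\cdots\otimes\varphi_{j-1}\otimes\eta_j$ factors through $G_1\otimes\cdots\otimes G_{j-1}\otimes(P_j/P_{j-1})$, and $P_j/P_{j-1}$ is a shift of $\FF[C]$. Tensoring with $\FF[C]$ is naturally isomorphic to forgetting the action and then inducing. Hence $\varphi_j\otimes{\rm id}_{\FF[C]}=0$, and the assertion for $j$ follows.
\end{proof}

\textbf{Proof of Proposition~\ref{prop:obstr}.}
Take the type given by Lemma~\ref{lem:lift}. We first show that every special $u\in H^*(W)$ of this type satisfies
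\begin{equation}
x_1\cdots x_m\St(u)\in H^*(W)\otimes H^{\ge m}(BC). \label{eq:div}
\end{equation}
Let $E_i=E_i(\FF[z])$. In the morphism $x_i(\rho_l\otimes\rho_j):E_i\otimes E_i\to\FF[d]$, the class $x_i$ may be applied to either factor, and the same is true of $x_i'$. So (\ref{eq:rho}) gives
$$x_i(\rho_l\otimes\rho_j)=x_i'(\rho_{l+1}\otimes\rho_j)=x_i(\rho_{l+1}\otimes\rho_{j-1})=\cdots=x_i(\rho_{l+j+1}\otimes\rho_{-1})=0.$$
Therefore the equivariant morphism $\varphi_i=x_i\,\rho_{2a_i}^{\otimes3}:E_i^{\otimes3}\to\FF[d]$ becomes zero in $D(W)$. Write $u=\rho(w)$ with $w\in H^*(W;\bigotimes_iE_i)$. Then
$$x_1\cdots x_m\St(u)=\pm(\varphi_1\otimes\cdots\otimes\varphi_m)\circ w^{\otimes3},$$
and Lemma~\ref{lem:nil} proves (\ref{eq:div}).

The Thom class $U\in H^k(W,W\setminus M)$ is a morphism $f_*\FF\to\FF[k]$ in $D(W)$. Tensoring it with $E\in D(W)$ gives Gysin maps $f_!:H^*(M;f^*E)\to H^{*+k}(W;E)$, natural in $E$. So $f_!$ takes special classes to special classes of the same type.

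By the Thom isomorphism, the class $U^{\otimes3}\in H^{3k}((W,W\setminus M)\times BC)$ equals $U\varepsilon$ for some $\varepsilon\in H^{2k}(M\times BC)$. Restricting to a normal disc and using (\ref{eq:St}) gives (i). Moreover $\St(f_!y)=\pm f_!(\St(y)\varepsilon)$. Now (ii) follows by applying (\ref{eq:div}) to $u=f_!y$ and integrating over $W$. \hfill$\Box$

\section{Exotic characteristic classes}
\label{section:exotic}

Let $V=C^r$, and give $BV$ a CW structure with finite skeleta. This section proves two propositions.

\begin{prop}
\label{prop:classes}
Let $r\ge2$ be even and suppose that $2m+1\le3^{r^2-2r}/r$. There is an odd integer $d$ with $27\le d\le2r9^r$ such that, for every skeleton $A$ of $BV$ of dimension at least $d$, there exist

(i) primitive classes $x_1,\ldots,x_{2m}\in H^d(BSG)$,

(ii) a stable oriented PL bundle $\gamma$ over the suspension $\Sigma A$,

(iii) $(\Sigma A\times BSO)$-manifolds $Z_1,\ldots,Z_{2m}$ of dimension $d$ with $\int_{Z_j}x_i(Z_j)=\delta_{ij}$.

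\noindent Here $\Sigma A\times BSO$ carries the product of $\gamma$ and the universal vector bundle.
\end{prop}

\begin{prop}
\label{prop:rigid}
Let $x\in H^d(BSG)$ be primitive, with $d\ge2$, and let $A$ be the skeleton of $BV$ of dimension $6d(k+d+2)$. Let $Y$ be a connected finite complex of dimension at most $d$, and $\nu$ an oriented $S^{k-1}$-fibration over $\Sigma A\times Y$. Then $x(\nu)$ is pulled back from $Y$.
\end{prop}

Recall that $SG=\Omega BSG$ is the degree one component $Q_1S^0$ of $QS^0$, with the composition product. A virtual finite $V$-set of cardinality $1$ defines a map $BV\to SG$. The unit map of real $K$-theory takes it to the corresponding virtual permutation bundle. Let $g_0:BV\to SG$ be defined by $1+[V]-3^r$. It is the composite
$$BV\to B\mathfrak S_{3^r}\to Q_{3^r}S^0\to Q_1S^0$$
of the regular representation in the symmetric group, the Barratt--Priddy map and a translation. We use the following known facts.

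\medskip
(A) Write $H^*(BV)=\wedge(u_1,\ldots,u_r)\otimes\FF[v_1,\ldots,v_r]$. The image of $H^*(B\mathfrak S_{3^r})$ contains the Dickson invariants $q_0,\ldots,q_{r-1}\in\FF[v_1,\ldots,v_r]$, which are algebraically independent and have degrees $|q_s|=2(3^r-3^s)$. It also contains M\`ui's classes $R_0,\ldots,R_{r-1}$, of degrees $|q_s|-1$, whose product $R$ is $u_1\cdots u_r$ times a non-zero polynomial in the $v_i$ \cite{Mu}.

(B) The map $H_*(B\mathfrak S_{3^r})\to H_*(Q_{3^r}S^0)$ is injective, and it takes the image of $H_*(BV)$ into the span of the Dyer--Lashof classes $Q^I[1]$ of length $r$. The algebra $H_*(SG)$ is free graded commutative on the translates of the non-zero admissible $Q^I[1]$ of positive degree which are not cubes under the loop sum (\cite{Ts}, \cite[Parts~I and II]{CLM}). Consequently, in degrees not divisible by $6$, the image of $H_*(BV)$ in $H_*(B\mathfrak S_{3^r})$ injects into the space of indecomposables $QH_*(SG)$.

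(C) If $d\equiv3\pmod6$, every primitive class in $H^{d-1}(SG)$ is the cohomology suspension $\sigma x$ of a primitive class $x\in H^d(BSG)$. Indeed, for a simply-connected $H$-space the suspension maps the indecomposables of degree $d$ onto the primitives of degree $d-1$ unless $d-1\equiv-2\pmod 6$ (\cite{Br}, \cite{Cl}). In odd degrees every indecomposable of $H^*(BSG)$ has a primitive representative \cite{MiM}.

(D) There is an equivalence $G/PL[\frac12]\simeq BO[\frac12]$, due to Sullivan, under which $SG\to G/PL$ corresponds to the unit map of real $K$-theory \cite[Chapters~4 and 5]{MM}. Thus, if $A$ is a finite complex and $g\in[A,SG]$ has image $1\in KO(A)$, then $g^{2^s}$ lifts to $SPL$ for some $s$.

\medskip
A \textit{lens product} is a product of $r$ standard lens spaces $S^{2j+1}/C$, with its standard map to $BV$.

\begin{lem}
\label{lem:count}
Let $r\ge2$ be even. For some $d\equiv3\pmod6$ with $27\le d\le2r9^r$, the images under $g_0$ of the lens products of dimension $d-1$ span a subspace of $QH_{d-1}(SG)$ of dimension at least $3^{r^2-2r}/r$.
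\end{lem}

\begin{proof}
Consider the $3^{r^2}$ classes $Rq_0^{j_0}\cdots q_{r-1}^{j_{r-1}}$ with $0\le j_s<3^r$. They are linearly independent. Their degrees are even, at least $26$, and less than $2r9^r$. Since $|q_0|\equiv4\pmod6$, one third of them have degree congruent to $2$ modulo $6$. There are $r9^r/3$ such degrees below $2r9^r$. So one of these degrees, say $d-1$, contains at least $3^{r^2-2r}/r$ of the classes.

The lens products are dual to the monomials in $u_1\cdots u_r\FF[v_1,\ldots,v_r]$. By (A), their images in $H_{d-1}(B\mathfrak S_{3^r})$ therefore span a space of at least this dimension. Now apply (B).
\end{proof}

\begin{lem}
\label{lem:PL}
For each skeleton $A$ of $BV$, there are maps $h:BC\to SG$ and $g:A\to SG$ such that $g$ lifts to $SPL$, and $g^*\zeta=\pm g_0^*\zeta$ on $A$ for every primitive $\zeta\in H^*(SG)$ with $h^*\zeta=0$.
\end{lem}

\begin{proof}
Define $h$ by the virtual $C$-set $1+j([C]-3)$, where the integer $j$ is to be chosen. For each subgroup of index $3$ in $V$, pull $h$ back along a surjection $V\to C$ with this kernel. Let $g_1:BV\to SG$ be the product of all these maps.

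A non-trivial element of $V$ lies outside exactly $3^{r-1}$ subgroups of index $3$. So on every non-trivial element, the permutation characters of $g_0$ and $g_1$ take the values $1-3^r$ and $(1-3j)^{3^{r-1}}$ respectively. In the $3$-adic integers, raising to the power $3^{r-1}$ maps $1+3\ZZ_3$ onto $1+3^r\ZZ_3$. Hence, given $N$, we can choose $j$ so that the two virtual representations differ by a multiple of $3^N(\RR[V]-3^r)$.

The class $\RR[V]-3^r$ has $3$-power order in $KO(A)$, since it comes from $BV$, which is acyclic away from $3$. So for large $N$ the maps $g_0$ and $g_1$ have the same image in $KO(A)$. By (D), $g=(g_0g_1^{-1})^{2^s}|_A$ lifts to $SPL$ for some $s$. If $\zeta$ is primitive and $h^*\zeta=0$, then $g_1^*\zeta=0$ and $g^*\zeta=2^sg_0^*\zeta$.
\end{proof}

\textbf{Proof of Proposition~\ref{prop:classes}.}
Take $d$ from Lemma~\ref{lem:count} and $h,g$ from Lemma~\ref{lem:PL}. Let $\gamma$ be the bundle over $\Sigma A$ whose clutching map is a lift of $g$. As $H_{d-1}(BC)$ is one dimensional, there are lens products $L_1,\ldots,L_{2m}$ whose images in $QH_{d-1}(SG)$ are independent modulo the image of $h_*$. We may assume that they map into $A$. Primitive cohomology classes are dual to indecomposable homology classes. So there are primitive $\zeta_i\in H^{d-1}(SG)$ with $h^*\zeta_i=0$ and $\langle g_0^*\zeta_i,[L_j]\rangle=\delta_{ij}$. By (C), we can choose primitive classes $x_i$ with $\sigma x_i=\pm\zeta_i$ and
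$$\langle x_i(\gamma),\Sigma[L_j]\rangle=\delta_{ij}.$$

The Thom spectrum $T$ of $\gamma$ lies in a cofibre sequence $S^0\to T\to\Sigma^\infty\Sigma A$, compatible with the Thom isomorphism. This gives an exact sequence
$$\pi_d(MSO\wedge T)\longrightarrow\widetilde\Omega^{SO}_{d-1}(A)\longrightarrow\Omega^{SO}_{d-1}.$$
The middle group equals $\widetilde\Omega^{SO}_{d-1}(BV)$ and is a $3$-group, while $\Omega_*^{SO}$ has no odd torsion. So the reduced bordism class of $L_j$ lifts to the first group. By PL transversality \cite{Wi}, the lift is represented by a $(\Sigma A\times BSO)$-manifold $Z_j$ whose fundamental class maps to $\Sigma[L_j]\in H_d(\Sigma A)$. Finally, $x_i$ is additive and vanishes on vector bundles, so $x_i(Z_j)$ is the pull-back of $x_i(\gamma)$. \hfill$\Box$

\medskip
Proposition~\ref{prop:rigid} comes from a contrast between two modules over the Steenrod algebra. We write $|\cdot|$ for degree.

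\begin{lem}
\label{lem:Steenrod}
(a) Let $\kappa\ge2$ and $\zeta\in H^{d-1}(\Omega^\kappa_0S^\kappa)$. Then $\theta\zeta=0$ for every Steenrod operation $\theta$ with $|\theta|+d-1>2d\kappa$.

(b) Let $0\ne w\in\widetilde H^*(BV)\otimes H^*(Y)$ have degree at most $D$. Then there is a Steenrod operation $\theta$ with $\theta w\ne0$ and $D<|\theta w|\le3D$.
\end{lem}

\begin{proof}
(a) Let $K_j$ be the space of unordered configurations of $j$ points in $\RR^\kappa$. There is a homology equivalence from the telescope of the stabilization maps $K_j\to K_{j+1}$ to $\Omega_0^\kappa S^\kappa$ \cite{Se}. These maps are injective in homology, and bijective in degrees at most $j/2$ \cite[Theorem~A]{RW}. The transfers which sum over all $i$-point subconfigurations give isomorphisms
$$H_*(K_j)\cong\bigoplus_{i\le j}H_*(K_i)/H_*(K_{i-1})$$
compatible with stabilization; this is Nakaoka's argument, recalled in \cite{RW}. Transfers commute with Steenrod operations. So $H^*(K_{2d})$ is a direct summand of $H^*(\Omega_0^\kappa S^\kappa)$ over the Steenrod algebra, and this summand contains all classes of degree at most $d$. It vanishes above the dimension $2d\kappa$ of $K_{2d}$.

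(b) Write the part of $w$ of lowest $Y$-degree as $\sum\alpha_j\otimes\eta_j$, with the $\eta_j$ independent and $\alpha_1\ne0$. By the Cartan formula, $\theta\alpha_1\ne0$ implies $\theta w\ne0$. Write $\alpha_1=\sum_Iu_If_I$, with exterior monomials $u_I$ and homogeneous polynomials $f_I$ in the $v_i$. Let $l$ be the largest polynomial degree of a non-zero $f_I$. If $l=0$, then the Bockstein of $\alpha_1$ is non-zero. If $l>0$, then $P^l\alpha_1=\sum u_If_I^3\ne0$, the sum being over those $I$ with $\deg f_I=l$. In both cases some operation takes $w$ to a non-zero class whose degree lies in $(|w|,3|w|]$. Repeat this until the degree first exceeds $D$.
\end{proof}

\textbf{Proof of Proposition~\ref{prop:rigid}.}
Put $\kappa=k+d+2$ and $D=2d\kappa$, so that $A$ is the $3D$-skeleton. Since $\dim Y\le d$, the restriction of $\nu$ to ${\rm pt}\times Y$ has a stable inverse $\mu$ with fibre $S^{d+1}$. Pull $\mu$ back to $\Sigma A\times Y$. The fibrewise suspension of $\nu\oplus\mu$ is an $S^\kappa$-fibration with a section. It is classified by a map to $BSF_\kappa$, where $SF_\kappa=\Omega_1^\kappa S^\kappa\simeq\Omega_0^\kappa S^\kappa$. On ${\rm pt}\times Y$ the fibration is stably trivial, and hence trivial because $\kappa>d+1$. So the classifying map factors through
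$$(\Sigma A\times Y)/({\rm pt}\times Y)=\Sigma(A\wedge Y_+).$$
Let $\phi:A\wedge Y_+\to SF_\kappa$ be the adjoint map. Then $x(\nu)+x(\mu)$ is, up to sign, the pull-back of the suspension of $w=\phi^*\sigma x\in\widetilde H^*(A)\otimes H^*(Y)$.

By Lemma~\ref{lem:Steenrod}(a), the Steenrod submodule generated by $w$ vanishes above degree $D$. The restriction $H^*(BV)\to H^*(A)$ is bijective in degrees below $3D$ and injective in degree $3D$. So Lemma~\ref{lem:Steenrod}(b) forces $w=0$. Thus $x(\nu)=-x(\mu)$. \hfill$\Box$

\section{Main Theorem}
\label{section:main}

\begin{thm}
\label{thm:main}
Let $n$ be sufficiently large and let $k\le n\exp(-3\sqrt{\log n})$. For every closed topological $(n+k)$-manifold $W$, there is a simply-connected, closed PL $n$-manifold which has no locally flat embedding into $W$.
\end{thm}

We first construct one building block for each pair of characteristic classes. In the situation of Proposition~\ref{prop:classes}, put $x_i'=x_{m+i}$ and $Z_i'=Z_{m+i}$ for $1\le i\le m$. Let $1\in H_0(BSO)$ be the class of a point, and let $b\in H_4(BSO)$ be dual to the Pontryagin class $p_1$. We also regard $1$ and $b$ as homology classes of any product of $BSO$ with a connected space.

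Let $N$ be a closed oriented smooth $6$-manifold, mapped to $BSO$ by its normal bundle, and let $y\in H^2(N;\ZZ)$. Wu's formula for $P^1$ gives
\begin{equation}
\int_Np_1y=-\int_Ny^3\quad\text{in }\FF. \label{eq:Wu}
\end{equation}
By (\ref{eq:St}), if $\int_Ny^3=1$ then
\begin{equation}
\int_N\St(y)\,\omega=\langle\omega,1+t^2b\rangle\quad\text{for all }\omega\in H^*(BSO). \label{eq:six}
\end{equation}

\begin{prop}
\label{prop:block}
For $1\le i\le m$ and $a\ge1$, there is a $(\Sigma A\times BSO)$-manifold $M_i$ of dimension $d+6$ with classes $y_0,\ldots,y_{3a}\in H^2(M_i)$ such that

(i) $x_j(M_i)=x_j'(M_i)=0$ for $1\le j\le m$, $j\ne i$,

(ii) $x_i'(M_i)\,y_l=x_i(M_i)\,y_{l-1}$ for $0\le l\le3a$, where $y_{-1}=0$,

(iii) $\int_{M_i}x_i(M_i)\St(y_{2a})\,\omega=\langle\omega,1+t^2b\rangle$ for all $\omega\in H^*(\Sigma A\times BSO)$.
\end{prop}

\begin{proof}
Let $K=(\CP^\infty)^{3a+1}$, with generators $y_0,\ldots,y_{3a}$ of $H^2$. For $s\in\ZZ$, put $h_s=1$ if $s\in\{6a,6a+2\}$ and $h_s=0$ otherwise. The homology of $K$ is generated by products of projective spaces. So there are closed oriented smooth $6$-manifolds $N,N'$, possibly disconnected, with maps to $K$ such that
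$$\int_Ny_ly_uy_v=h_{l+u+v},\qquad\int_{N'}y_ly_uy_v=h_{l+u+v-1}\qquad(0\le l,u,v\le3a).$$
We claim that
\begin{equation}
\int_{N'}y_l\,\omega=\int_Ny_{l-1}\,\omega\qquad\text{for }0\le l\le3a,\ \omega\in H^4(BSO\times K). \label{eq:chain}
\end{equation}
Let $\omega=y_uy_v$. For $l\ge1$ both sides are $h_{l+u+v-1}$. For $l=0$ the left side vanishes since $u+v-1<6a$. Next let $\omega=p_1$. By (\ref{eq:Wu}) the claim becomes $h_{3l-1}=h_{3l-3}$, and both numbers are non-zero exactly when $l=2a+1$. This proves (\ref{eq:chain}).

Let $B'=\Sigma A\times BSO\times K$, with the bundle pulled back from the first two factors. Using Whitney sum in $BSO$, we regard $(Z_i\times N)\sqcup(Z_i'\times N')$ as a $B'$-manifold. By (S), it is bordant to a $B'$-manifold $M_i$ for which $M_i\to B'$ is $7$-connected. On $Z_i\times N$, each of the classes $x_j,x_j'$ is pulled back from a class of top degree on $Z_i$, and similarly on $Z_i'\times N'$. So bordism invariance gives, for all $\omega\in H^6(B')$ and $j\ne i$,
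$$\int_{M_i}x_i\omega=\int_N\omega,\qquad\int_{M_i}x_i'\omega=\int_{N'}\omega,\qquad\int_{M_i}x_j\omega=\int_{M_i}x_j'\omega=0,$$
where $N$ and $N'$ are mapped to a point of $\Sigma A$. All classes of degree at most $6$ on $M_i$ come from $B'$. Hence (i) follows by Poincar\'e duality, and so does (ii), in view of (\ref{eq:chain}). Since $\int_Ny_{2a}^3=h_{6a}=1$, (iii) follows from (\ref{eq:six}).
\end{proof}

\textbf{Proof of Theorem~\ref{thm:main}.}
An embedding of a simply-connected manifold lifts to the orientation cover of $W$, so we may assume that $W$ is oriented. Replacing $W$ by $W\times S^1$ if $k=0$, we may assume that $k\ge1$.

\medskip
\underline{Step 1}. \textit{The parameters.} Put $m=21k$, and let $r$ be the least positive even integer with $3^{r^2-2r}/r\ge43n$. For large $n$ we have $r\le\sqrt{\log_3n}+4$. Proposition~\ref{prop:classes} applies, and it gives an odd $d\ge27$ with
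$$d\le2r9^r\le\exp\bigl((2\sqrt{\log3}+o(1))\sqrt{\log n}\bigr).$$
Since $2\sqrt{\log3}<3$, for large $n$ we get
\begin{equation}
n\ge100\,d(k+d). \label{eq:large}
\end{equation}
Let $A$ be the skeleton of $BV$ of dimension $6d(k+d+2)$, and take the corresponding $x_i,x_i'$ and $\gamma$. Put $s=\dim A+d+1$, so that $2k<s\le7d(k+d)$.

Let $Q$ be the least power of $3$ with $2Q>k$; then $Q\le3k/2$. Write
$$n-md=6\ell+q,\qquad Q\mid\ell,\qquad1\le q\le6Q\le9k.$$
By (\ref{eq:large}), $n-md\ge79\,d(k+d)$. It follows that $\ell\ge m$, that $n\ge2s$, and that $c=2\ell+q$ exceeds $s$.

\medskip
\underline{Step 2}. \textit{The manifold.} Let $(a_1,\ldots,a_m)$ be the type given by Proposition~\ref{prop:obstr} for $W$ and the classes $x_i(W),x_i'(W)$. From now on, ``special'' refers to this type. Let $M_i$, with classes $y^{(i)}_l$, be given by Proposition~\ref{prop:block} for $a=a_i$. Put
$$M_0=M_1\times\cdots\times M_m\times(\CP^3)^{\ell-m}\times S^q,\qquad B=(\Sigma A)^m\times BSO,$$
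where $B$ carries the product of $m$ copies of $\gamma$ and the universal vector bundle. Map $M_i$ to the $i$-th copy of $\Sigma A$, and add up the maps of all the factors to $BSO$. This makes $M_0$ an $n$-dimensional $B$-manifold. By additivity and Proposition~\ref{prop:block}(i), the classes $x_i(M_0),x_i'(M_0)$ are the pull-backs of $x_i(M_i),x_i'(M_i)$.

Let $\bar y\in H^c(M_0)$ be the product of the classes $y^{(i)}_{2a_i}$, the hyperplane classes of the factors $\CP^3$, and a generator of $H^q(S^q)$. By Proposition~\ref{prop:block}(ii), the class $\sum_ly_l^{(i)}z^l\in H^2(M_0;\Lambda_{a_i})$ is killed by $x_i'-zx_i$. So it lifts to $H^2(M_0;E_i(\Lambda_{a_i}))$. Multiplying these lifts shows that $\bar y$ is special.

By Proposition~\ref{prop:block}(iii), (\ref{eq:six}) and (\ref{eq:St}), for each homogeneous $\omega\in H^*(B)$ we have
\begin{equation}
\int_{M_0}x_1\cdots x_m\St(\bar y)\,\omega=\pm t^q\bigl\langle\omega,(1+t^2b)^\ell\bigr\rangle, \label{eq:number}
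\end{equation}
where the power is taken in the commutative Pontryagin ring $H_*(BSO)[t]$. In characteristic $3$,
$$(1+t^2b)^\ell=(1+t^{2Q}b^Q)^{\ell/Q},$$
and $b^Q$ has degree $4Q>2k$. Thus (\ref{eq:number}) equals $\pm t^q$ for $\omega=1$, and it vanishes when $0<|\omega|\le2k$.

By (S), there is a $B$-bordism $X$ from $M_0$ to a manifold $M$ such that $M\to B$ is $s$-connected, and $X$ has only handles of index at most $s$ relative to $M_0$. In particular $M$ is connected and simply-connected. Form $E=\bigotimes_iE_i(\Lambda_{a_i})$ on $X$, using the classes $x_i,x_i'$ pulled back from $B$. This complex is an iterated extension of shifts $\FF[j]$ with $j\ge0$. As $c>s$, we have $H^{c+1}(X,M_0;E)=0$. So $\bar y$ extends to a special class on $X$. Its restriction $y\in H^c(M)$ is special with respect to $x_i(M),x_i'(M)$. By bordism invariance, (\ref{eq:number}) holds for $(M,y)$ as well.

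\medskip
\underline{Step 3}. \textit{The normal fibration.} Suppose that $f:M\to W$ is a locally flat embedding. By Fadell \cite{Fa}, it has a normal $S^{k-1}$-fibration $\nu$, whose sum with the tangent fibration of $M$ is the restriction of the tangent fibration of $W$. Hence $x(M)=x(\nu)+f^*x(W)$ for every primitive $x\in H^d(BSG)$.

We claim that $x(\nu)=0$. Regard $x(\nu)$ as an element of $H^d(B)\cong H^d(M)$. Single out one factor $\Sigma A$ of $B$, and let $Y$ be the $d$-skeleton of the product of the other factors. Since $\dim(\Sigma A\times Y)\le s$, the inclusion $\Sigma A\times Y\to B$ lifts to $M$ up to homotopy. By Proposition~\ref{prop:rigid}, $x(\nu)$ has no K\"unneth component of positive degree in the chosen factor. This holds for each of the $m$ factors, so $x(\nu)\in H^d(BSO)$. That group is zero, since $d$ is odd.

Therefore $f^*x_i(W)=x_i(M)$ and $f^*x_i'(W)=x_i'(M)$ for all $i$.

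\medskip
\underline{Step 4}. \textit{The contradiction.} By Step~3, Proposition~\ref{prop:obstr} applies to $y$. The components of $\varepsilon$ in $H^*(M)$ have degree at most $2k<s$, so they come from $B$. By (\ref{eq:number}) and Proposition~\ref{prop:obstr}(i),
$$\int_Mx_1\cdots x_m\St(y)\,\varepsilon=\pm t^{q+k}.$$
This is a non-zero class of degree $2(q+k)\le20k<m$, contrary to Proposition~\ref{prop:obstr}(ii). \hfill$\Box$

\section{Embedding of smooth manifolds in codimension one}
\label{section:codimone}

We begin with three known results.

\medskip
(E) A simply-connected, closed smooth $5$-manifold is determined by its group $H_2(\,\cdot\,;\ZZ)$ together with the homomorphism $w_2$ on this group. The torsion subgroup has the form $G\oplus G$ or $G\oplus G\oplus\ZZ/2$. Every such manifold is a connected sum of one manifold $X_j$, $-1\le j\le\infty$, and manifolds $M_l$, $1<l\le\infty$. Here $X_{-1}=SU(3)/SO(3)$, $X_0=S^5$, $X_\infty=S^2\tilde\times S^3$ and $M_\infty=S^2\times S^3$. For the remaining indices, $X_j$ is non-spin with $H_2=(\ZZ/2^j)^2$, and $M_l$ is spin with $H_2=(\ZZ/l)^2$ \cite{Ba}.

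(F) A map from a simply-connected finite $3$-complex to a simply-connected smooth $6$-manifold is homotopic to a homotopy equivalence onto a compact submanifold of codimension zero with simply-connected boundary. This is a case of the embedding theorem of \cite{Wa1}.

(G) One closed $5$-manifold contains all simply-connected, closed, indefinite $4$-manifolds, and one contains $\#r\CP^2$ for all $r$, the embeddings being locally flat \cite[Section~5]{DWY}.

\medskip
As in \cite{DWY}, we also use that hypersurfaces of $W_1$ and $W_2$ have a connected sum which embeds in $W_1\#W_2$.

\begin{thm}
\label{thm:codimone}
Let $n\ge2$. A closed $(n+1)$-manifold containing a locally flat copy of every simply-connected, closed smooth $n$-manifold exists if and only if $n\le5$.
\end{thm}

\begin{proof}
\underline{Case 1}. Suppose $n\le4$. For $n=2,3$ the only manifold to be embedded is the sphere, by the Poincar\'e conjecture when $n=3$. By the theorems of Donaldson \cite{Do} and Freedman \cite{Fr}, a simply-connected, closed smooth $4$-manifold which is not indefinite is homeomorphic to $\#r\CP^2$ for some $r\ge0$. So the connected sum of the two manifolds in (G) will do.

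\medskip
\underline{Case 2}. Suppose $n=5$. In this case (co)homology is integral. Let $W_0$ be obtained from $X_{-1}\times S^1$ by surgery on ${\rm pt}\times S^1$. It is simply-connected, and $\pi_2(W_0)$ has an element $\alpha$ of order $2$, coming from $X_{-1}$, on which $w_2$ is non-zero.

Let $P_l=S^2\cup_le^3$. Apply (F) either to the constant map $P_l\to S^6$ or, when $l=2^j$, to an extension $P_l\to W_0$ of $\alpha$. We get a submanifold $N\simeq P_l$. By Lefschetz duality there is an exact sequence
$$0\to H^3(P_l)\to H_2(\partial N)\to H_2(P_l)\to0.$$
So $H_2(\partial N)$ has order $l^2$ and is generated by two elements. By (E) it is $(\ZZ/l)^2$. The manifold $\partial N$ is spin in the first case and non-spin in the second. Thus every $M_l$ embeds in $S^6$ (for $l=\infty$ this is clear), and $X_j$ embeds in $W_0$ for $0\le j<\infty$. Taking connected sums, we see that every simply-connected, closed smooth $5$-manifold embeds smoothly in
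$$W_0\,\#\,(X_{-1}\times S^1)\,\#\,(X_\infty\times S^1).$$

\medskip
\underline{Case 3}. Suppose $n\ge6$, and let $W$ be a closed $(n+1)$-manifold. In this case the coefficients are $\FF_2$. Put $q=\lfloor n/2\rfloor\ge3$. For a closed $n$-manifold $N$, define a $q$-linear form on $H^2(N)$ by
$$F_N(u_1,\ldots,u_q)=\begin{cases}\int_Nu_1\cdots u_q&\text{if }n=2q,\\ \int_Nu_1\cdots u_{q-1}Sq^1u_q&\text{if }n=2q+1.\end{cases}$$
Let $U=\FF_2^m$ with $m$ large, and let $s=\lfloor m/4\rfloor$. Let $\mathcal F$ be the set of forms $\theta^*F_N$ on $U$, where $N$ is closed, oriented and smooth, and $\theta:U\to H^2(N)$ is linear. Disjoint union makes $\mathcal F$ a vector space.

For a sequence $I=(i_1<\cdots<i_q)$ in $\{1,\ldots,s\}$, write $u_I=(u_{i_1},\ldots,u_{i_q})$. Call $F\in\mathcal F$ \textit{degenerate} if there are $u_1,\ldots,u_s,v_1,\ldots,v_s\in U$ such that the $u_i$ are linearly independent modulo the span of the $v_i$, and
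\begin{equation}
F(u_I)=F(v_I)\quad\text{for all }I. \label{eq:deg}
\end{equation}

For fixed such vectors, the $\binom sq$ linear conditions (\ref{eq:deg}) on $\mathcal F$ are independent. To see this, fix $I$. If $n$ is even, take $N=(S^2)^q$ and send $u_{i_1},\ldots,u_{i_q}$ to the generators of the factors. If $n$ is odd, take $N=(S^2)^{q-2}\times X_{-1}$, send the first $q-2$ of these vectors to the generators of the spheres, and send the last two to $w_2(X_{-1})$; recall that $w_2Sq^1w_2\ne0$ on $X_{-1}$. Send all other $u_i$ and all $v_i$ to zero. The resulting form violates only the condition indexed by $I$.

So the proportion of degenerate forms in $\mathcal F$ is at most $2^{2ms-\binom sq}$. Since $q\ge3$, this is less than $1$ for large $m$. Choose $F\in\mathcal F$ which is not degenerate. Applying (S) over $K(U^*,2)\times BSO$, we can represent $F$ by a smooth manifold $M$ whose map to this space is $3$-connected. Then $M$ is simply-connected, $H^2(M)=U\oplus\FF_2$, and $F$ is the restriction of $F_M$.

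Suppose that $M$ has a locally flat embedding into $W$. It is two-sided, and so it has a bicollar \cite{Bro}. We argue as in \cite[Proposition~2.1]{DWY}. Cutting $W$ along $M$ gives a compact manifold $X$ with two boundary inclusions $i_0,i_1:M\to X$. By the Mayer--Vietoris sequence, the cokernel of $i_0^*+i_1^*:H^2(X)\to H^2(M)$ has dimension at most $\beta=\dim H^3(W)$. Hence the image of $(i_0^*,i_1^*)$ contains a subspace $R\subset U\oplus U$ on which $(u,v)\mapsto u+v$ is injective, with
$$\dim R\ge m-1-\beta\ge3s+2$$
for large $m$. Since $i_{0*}[M]=i_{1*}[M]$, any $s$ elements $(u_i,v_i)$ of $R$ satisfy (\ref{eq:deg}).

If one of the two projections $R\to U$ has a kernel of dimension at least $s$, then $s$ independent elements of this kernel show that $F$ is degenerate, after exchanging $u$ and $v$ if necessary. Otherwise we choose pairs $(u_i,v_i)\in R$ successively so that $u_1,v_1,\ldots,u_s,v_s$ are independent. At each stage we must avoid the pairs for which $u$, $v$ or $u+v$ lies in the span of the vectors already chosen. There are at most $3\cdot2^{3s}<|R|$ such pairs, so the choice is possible, and again $F$ is degenerate. This contradiction shows that $M$ does not embed into $W$.
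\end{proof}

\end{document}
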